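# Large-time behavior and recurrent wave breaking for the nonlinear variational wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study conservative solutions of $u_{tt}-c(u)(c(u)u_x)_x=0$ for large times, for a class of wave speeds that includes those of nematic liquid crystals. The data are arbitrary nontrivial, compactly supported, finite-energy perturbations of a constant at which $c'\neq0$. In units where $\min c=1$, all such solutions converge to the same self-similar profile, uniformly in a region $|x|\ge t+y_0\sqrt t$. The profile has infinitely many cusps. For $y\ge y_0$, the energy beyond $t+y\sqrt t$ tends to $\gamma^2/(2y^2)$, with $\gamma$ independent of the perturbation. The mean distance of the total energy from the rays $|x|=t$ is of exact order $\sqrt t$. Along almost every outgoing characteristic in the above region wave breaking recurs forever, and we give an asymptotic formula for the breaking times.

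## 1. Introduction

This paper concerns the behavior, as $t\to\infty$, of solutions $u=u(t,x)$ of the nonlinear variational wave equation

$$u_{tt}-c(u)(c(u)u_x)_x=0,\qquad x\in\mathbb R. \tag{1.1}$$

Saxton [15] obtained (1.1) for the angle of a planar director field in a nematic liquid crystal. In that case

$$c(u)^2=k_1\sin^2u+k_3\cos^2u,\qquad k_1,k_3>0,\quad k_1\ne k_3. \tag{1.2}$$

With $R=u_t+c(u)u_x$ and $S=u_t-c(u)u_x$, the conserved energy has density $\frac14(R^2+S^2)$. Weak waves moving in one direction are modeled by the Hunter–Saxton equation [10].

### 1.1. Wave breaking and conservative solutions

Glassey, Hunter and Zheng [8] found smooth data for which $R$ or $S$ blows up while $u$ stays bounded. This is called wave breaking. For monotone $c$, on the other hand, rarefactive data give global smooth solutions [17]. Bressan and Zheng [3] continued solutions past breaking without loss of energy. Holden and Raynaud [9] made these conservative solutions into a semigroup by adding two measures $\mu,\nu$, with absolutely continuous parts $\frac14R^2dx$ and $\frac14S^2dx$. Uniqueness is proved in [2]. We write $\mathcal E(t)=\mu(t)+\nu(t)$ for the energy measure.

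Galtung and Grunert [6] showed that a characteristic on which $R$ or $S$ is initially large enough breaks within an explicit time interval. Their argument ends when $c'(u)$ changes sign along the characteristic. It therefore locates one breaking event close to the initial time.

For the Hunter–Saxton equation the long run is understood as well. Convergence to a self-similar kink wave was conjectured in [10] and proved in [11, 7], where explicit solution formulas are available. No such formulas are known for (1.1)–(1.2), and we are not aware of an asymptotic profile for it in the literature.

### 1.2. Prediction for large times

We assume the following throughout.

- **(A1)** $c$ is smooth, $c,c',c''$ are bounded, $c\ge c(0)=1$, $c''(0)=4$ and $c'''(0)=0$.
- **(A2)** $0$ and $u_\infty\neq0$ lie in a compact interval $I$ such that $uc'(u)>0$ on $I\setminus\{0\}$, and $c>c_\infty:=c(u_\infty)$ at both endpoints.
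- **(A3)** $u_0-u_\infty$ and $\mathcal E(0)$ have compact support, and $0<\mathcal E(0,\mathbb R)<\infty$.

The numbers $1$ and $4$ are normalizations. For (1.2), and every $u_\infty\notin\frac\pi2\mathbb Z$, we obtain (A1) and (A2) by moving the nearest minimum of $c$ to the origin and rescaling $u$ and $x$. The data need not be small or smooth, and $\mathcal E(0)$ may have a singular part.

We construct a profile $\Phi$, a constant $\gamma>0$ and a phase $\phi(\rho)=\rho+\sigma\ln\rho+\phi_0$, which depend only on $c$ and $u_\infty$. For every solution there is then a number $y_0$ with the following properties.

- **Universal profile.** $u(t,x)-\Phi(|x|/t)\to0$ uniformly for $|x|\ge t+y_0\sqrt t$. For $y\ge y_0$, the energy to the right of $t+y\sqrt t$ tends to $\gamma^2/(2y^2)$.
- **Location of the total energy.** The integral $\int\big||x|-t\big|\,d\mathcal E(t)$ is of exact order $\sqrt t$. In particular the local energy is $O(t^{-1/2})$.
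- **Late breaking times.** For almost every $y>y_0$ there is a forward characteristic $x=t+(y+o(1))\sqrt t$ whose late breaking times $t_k$ are given by $\phi\big(\frac{2\gamma}y\sqrt{t_k}+\frac\gamma2\big)=k\pi+o(1)$.

The precise statements are Theorems 5.2–5.4. Along these characteristics $c'(u)$ changes sign infinitely often, and each late sign change is followed by one breaking event. Section 5.4 states what remains open.

The idea is that a right-moving wave, written as a function of time and of the energy ahead of it, approximately solves a nonlinear Klein–Gordon equation in light-cone coordinates. Rescaling $(t,x)$ acts as a Lorentz boost, and $\Phi$ corresponds to the boost-invariant solution. Such solutions are known to be universal near the light cone for the integrable Maxwell–Bloch system; see Manakov [14] and Li and Miller [13].

Scaling alone gives convergence only in a region carrying energy $O(1/t)$ (Section 3). To reach a region of positive energy, we prove stability through about $\sqrt t$ oscillations, at the regularity of the energy (Section 4). This combines a relative energy, in the spirit of [4], with Strichartz's inequality [16] and a linear estimate in hyperbolic coordinates [12]. The linear estimate is an analogue of that of Banica and Vega [1] for self-similar solutions of the cubic Schrödinger equation. The logarithm in $\phi$ is the familiar long-range correction for one-dimensional Klein–Gordon equations [5].

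## 2. Background

We recall what we need from [9]; see also [6, Section 2], whose labels are $(\xi,\eta)=(\alpha,-\beta)$. A conservative solution is represented by locally Lipschitz functions $t,x,U,J$ of $(\alpha,\beta)\in\mathbb R^2$, with $u(t,x)=U$. Their $\alpha$-derivatives are locally Lipschitz in $\beta$, and conversely. With $c=c(U)$,

$$\begin{gathered}x_\alpha=ct_\alpha\ge0,\qquad x_\beta=-ct_\beta\le0,\qquad J_\alpha\ge0\ge J_\beta,\\ (cU_\alpha)^2=2x_\alpha J_\alpha,\qquad(cU_\beta)^2=2x_\beta J_\beta,\end{gathered}\tag{2.1}$$

and

$$\begin{gathered}x_{\alpha\beta}=\frac{c'}{2c}(x_\alpha U_\beta+x_\beta U_\alpha),\qquad J_{\alpha\beta}=\frac{c'}{2c}(J_\alpha U_\beta+J_\beta U_\alpha),\\ U_{\alpha\beta}=\frac{c'}{2c^3}(x_\alpha J_\beta+x_\beta J_\alpha)-\frac{c'}{2c}U_\alpha U_\beta.\end{gathered}\tag{2.2}$$

Both $x_\alpha+J_\alpha$ and $|x_\beta+J_\beta|$ are locally bounded away from zero. Horizontal lines are forward characteristics and vertical lines are backward ones.

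Each level set $\{t=T\}$ contains a Lipschitz curve $\mathcal C_T$ along which $\alpha$, $-\beta$ and $x$ are nondecreasing and run from $-\infty$ to $\infty$. On this curve,

$$\mu(T)=x_\#(J_\alpha\,d\alpha),\qquad\nu(T)=x_\#(J_\beta\,d\beta).$$

The solution in a rectangle spanned by an arc of $\mathcal C_0$ is determined by the data on that arc.

It is convenient to take square roots in (2.1). Set

$$v=\int_0^U\sqrt{c(s)}\,ds,\qquad\theta(v)=\tfrac12\ln c(U),\qquad K(v)=\tfrac12\theta'(v).$$

By (A1), $\theta\ge0$ and $K$ are bounded and Lipschitz, and for some constant $\kappa$,

$$\theta=v^2+O(v^4),\qquad K=v+\kappa v^3+O(v^4).$$

There are functions $a,b,p,q$ such that

$$(a^2,ab,b^2)=(e^{-\theta}x_\alpha,\ v_\alpha,\ 2e^{-\theta}J_\alpha),\qquad(p^2,pq,q^2)=(-e^{-\theta}x_\beta,\ v_\beta,\ -2e^{-\theta}J_\beta)$$

and

$$a_\beta=-Kp^2b,\quad b_\beta=-Kq^2a,\quad p_\alpha=-Ka^2q,\quad q_\alpha=-Kb^2p,\quad v_\alpha=ab,\quad v_\beta=pq.\tag{2.3}$$

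Indeed, on almost every vertical line (2.2) is a linear differential equation for the first triple. It is the equation that $(a^2,ab,b^2)$ satisfies when $(a,b)$ solves the first two equations of (2.3). By (2.1) the triple has this form at one point, and hence on the whole line. The second triple is treated in the same way.

Along characteristics, $R=b/a$ and $S=q/p$. As in [6], wave breaking along a forward characteristic means $x_\beta=0$, that is, $p=0$.

By (2.3) the following forms are closed, and the last two define $L$ and $M$:

$$\begin{aligned}dt&=e^{-\theta}(a^2d\alpha+p^2d\beta),&dx&=e^{\theta}(a^2d\alpha-p^2d\beta),\\ dL&=e^{-\theta}(q^2d\beta+b^2d\alpha),&dM&=e^{\theta}(q^2d\beta-b^2d\alpha).\end{aligned}\tag{2.4}$$

We will compare solutions at equal values of $\tau=\frac12(t+x)$ and $m=\frac12(L+M)$. These satisfy

$$d\tau=\cosh\theta\,a^2d\alpha-\sinh\theta\,p^2d\beta,\qquad dm=\cosh\theta\,q^2d\beta-\sinh\theta\,b^2d\alpha.\tag{2.5}$$

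The system (2.3)–(2.5) has three symmetries.

- *Relabeling.* We may make increasing bi-Lipschitz changes of $\alpha$ and of $\beta$, keeping $a^2d\alpha$, $ab\,d\alpha$, $p^2d\beta$, and so on, fixed. We may also change the sign of $(a,b)$ on a measurable set of $\alpha$, or of $(p,q)$ on a measurable set of $\beta$.
- *Scaling by $\lambda>0$.* We may divide $a,p$ by $\sqrt\lambda$ and multiply $b,q$ by $\sqrt\lambda$. This divides $t,x,\tau$ by $\lambda$ and multiplies $L,M,m$ by $\lambda$.
- *Duality.* We may exchange $(\alpha,a,b,\tau)$ with $(\beta,q,p,m)$.

Finally, we place the origin at a point of $\mathcal C_0$ to the right of the support of the data, and let $t,x,L,M$ vanish there. This translation in $x$ does not affect our theorems. The solution is constant in the quadrant $\alpha\ge0\ge\beta$, so after relabeling,

$$v=v_\infty,\quad a=1,\quad b=0\qquad\text{on }\{\beta=0,\ \alpha\ge0\},\tag{2.6}$$

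where $v_\infty$ corresponds to $u_\infty$. For every $x$ there is a point of $\mathcal C_T$ above $x$ at which

$$\mathcal E(T,(x,\infty))=M/2.\tag{2.7}$$

We put

$$n(\beta)=\int_0^\beta q^2(0,\beta')\,d\beta'$$

and assume for now that $n(\beta)>0$ for some $\beta>0$. The proof of Theorem 5.2 shows that this always holds.

## 3. The self-similar solution

### 3.1. Construction

With $z=\alpha\beta$, the ansatz

$$v=F(z),\qquad a=q=A(z),\qquad b=\beta B(z),\qquad p=\alpha B(z)$$

reduces (2.3) and (2.6) to

$$F_z=AB,\qquad A_z=-zK(F)B^3,\qquad(zB)_z=-K(F)A^3,$$

with $F(0)=v_\infty$ and $A(0)=1$. Substituting $B=-z^{-1}\int_0^zK(F)A^3$ gives a local solution by contraction. In terms of $r=2\sqrt z$ and $w=\sqrt z\,B/A$,

$$F_r=A^2w,\qquad w_r=-\frac wr-KA^2(1-w^4),\qquad A_r=-KA^3w^3.\tag{3.1}$$

The functions $H=\theta(F)+\operatorname{artanh}(w^2)$ and $G=A^2\sqrt{1-w^4}$ then satisfy

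$$H_r=-\frac{2w^2}{r(1-w^4)},\qquad(\ln G)_r=-w^2H_r.\tag{3.2}$$

**Lemma 3.1.** *The solution of (3.1) is global. The function $H$ decreases strictly from $\theta(v_\infty)$ to $0$, and $G$ increases from $1$ to a finite limit $G_\infty$.*

*Proof.* By (3.2), $0\le H\le\theta(v_\infty)$ and $1\le G\le e^{\theta(v_\infty)}$. Thus $|w|$ stays away from $1$, and $A$ stays away from $0$ and $\infty$. By (A2), $F$ remains in the image of $I$, where $K$ vanishes only at $0$. Hence the solution is global. By uniqueness it never reaches $(F,w)=(0,0)$, so the zeros of $w$ are simple and $H$ is strictly decreasing.

Suppose that $\lim H>0$. Then $|w|+|K(F)|$ is bounded away from zero, and so is $|w|+|w_r|$ for large $r$. Since $w_{rr}$ is bounded for large $r$, the integral $\int_r^{r+1}w^2$ is bounded away from zero. Now (3.2) gives $H\to-\infty$, a contradiction. ∎

Differentiation shows that the potentials (2.4) of this solution are

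$$(t,x)=\alpha G\,(e^{-H},e^{H}),\qquad(L,M)=\beta G\,(e^{-H},e^H),\qquad(\tau,m)=(\alpha,\beta)\,G\cosh H.\tag{3.3}$$

In particular $x/t=e^{2H}$ decreases from $c_\infty$ to $1$. We define the continuous **profile** $\Phi:[1,\infty)\to\mathbb R$ by

$$\int_0^{\Phi(e^{2H})}\sqrt{c(s)}\,ds=F,\qquad\Phi(1)=0,\qquad\Phi=u_\infty\ \text{ on }[c_\infty,\infty).$$

At a positive zero $r_k$ of $w$, the function $F$ varies like $(r-r_k)^2$ and $H$ like $(r-r_k)^3$. So $\Phi$ has a cusp of exponent $2/3$ there. The next lemma shows that there are infinitely many such zeros.

### 3.2. Asymptotics

For the self-similar solution, $\rho=2\sqrt{\tau m}$ satisfies

$$\frac\rho r=A^2(\cosh\theta+w^2\sinh\theta),\qquad\frac{d\rho}{dr}=A^2(\cosh\theta-w^2\sinh\theta)>0.\tag{3.4}$$

We may therefore write $F=f(\rho)$ and regard $w$ and $H$ as functions of $\rho$.

**Lemma 3.2.** *There are $\gamma>0$ and $\phi_0\in\mathbb R$ such that, with $\sigma=\frac38\kappa\gamma$ and $\phi(\rho)=\rho+\sigma\ln\rho+\phi_0$,*

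$$f=\sqrt{\gamma/\rho}\,\cos\phi+O(\rho^{-1}),\qquad w=-\sqrt{\gamma/\rho}\,\sin\phi+O(\rho^{-1}).$$

*Moreover $f'=O(\rho^{-1/2})$, $w'=-K(f)+O(\rho^{-3/2})$, and*

$$K'(f)=Q(\rho)+O(\rho^{-3/2}),\qquad Q(\rho):=1+\frac{8\sigma}\rho\cos^2\phi(\rho).\tag{3.5}$$

*Proof.* We have $H=f^2+w^2+O(H^2)$, and both quantities in (3.4) equal $A^2(1+O(H^2))$. Hence, for $\rho\ge1$,

$$f'=w+O(H^{5/2}),\qquad w'=-\frac w\rho-K(f)+O(H^{5/2}),\qquad H'=-\frac{2w^2}\rho\big(1+O(H^2)\big).$$

The function $\tilde H=H+fw/\rho$ therefore satisfies, for large $\rho$,

$$\tilde H'=-\frac{\tilde H}\rho\big(1+O(H+\rho^{-1})\big).$$

Since $H\to0$, this gives first $H=O(\rho^{-1/2})$, then convergence of $\ln(\rho\tilde H)$, and finally $\rho H=\gamma+O(\rho^{-1})$ with $\gamma>0$.

The angle $\psi=\arg(f-iw)$ satisfies

$$\psi'=1+\rho^{-1}\big(\kappa\gamma\cos^4\psi-\sin\psi\cos\psi\big)+O(\rho^{-3/2}).$$

The bracket has mean value $\sigma$. Integrating its oscillating part by parts gives $\psi=\phi+O(\rho^{-1/2})$. The claims follow, since $K'(f)=1+3\kappa f^2+O(|f|^3)$. ∎

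On the quadrant $\tau,m>0$ we define the reference functions

$$f=f(2\sqrt{\tau m}),\quad\bar R=\sqrt{m/\tau}\,w,\quad\bar T=\sqrt{\tau/m}\,w,\quad\bar\theta=\theta(f),\quad\bar K=K(f).$$

The first three are the values of $v$, $b/a$ and $p/q$ for the self-similar solution. By (2.5), its equations for $v_\beta$ and $(p/q)_\alpha$ read

$$\bar T=\cosh\bar\theta\,f_m-\sinh\bar\theta\,\bar T^2f_\tau,\qquad\cosh\bar\theta\,\bar T_\tau-\sinh\bar\theta\,\bar R^2\bar T_m=-\bar K(1-\bar R^2\bar T^2).\tag{3.6}$$

### 3.3. Convergence near the leading characteristic

We return to the given solution. Scale it by a large $\lambda$, and relabel so that $a=1$ on $\beta=0$, while $p^2+q^2=1$ and $q\ge0$ on $\alpha=0$. For bounded $\beta$, the old point $(\alpha,\beta)$ receives the new labels

$$\big(\alpha/\lambda,\ \lambda n(\beta)+O(\lambda^{-1})\big).\tag{3.7}$$

Fix $Z\ge1$. For large $\lambda$, the new interval $0\le\beta\le Z$ comes from a subset of a fixed bounded interval of old labels. In the new variables we therefore have $\|p(0,\cdot)\|_{L^2(0,Z)}\le C\lambda^{-1/2}$.

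**Lemma 3.3.** *For large $\lambda$, the rescaled functions $v,a,b,t,x,L,M$ differ on $[0,Z]^2$ from those of the self-similar solution by at most $C_Z\lambda^{-1/2}$. For $p$ and $q$ the difference is at most $C_Z(\lambda^{-1/2}+|p(0,\beta)|)$.*

*Proof.* Integrate

$$d(x-M)=e^\theta\big((a^2+b^2)d\alpha-(p^2+q^2)d\beta\big)$$

around $[0,\alpha]\times[0,\beta]$. This bounds $\int(a^2+b^2)d\alpha$ and $\int(p^2+q^2)d\beta$ on all coordinate lines in the square. By (2.3) and Gronwall's inequality, $a,b,p,q$ are bounded independently of $\lambda$.

Let $d_1(\beta)$ be the supremum over $\alpha$ of the differences in $v,a,b$, and let $d_2(\beta)$ be the same for $p,q$. On $\alpha=0$ we have $|q-1|\le|p|$. Gronwall's inequality in $\alpha$ thus gives $d_2\le C(|p(0,\beta)|+d_1)$. Also $d_1\le C\int_0^\beta(d_1+d_2)$, so $d_1\le C\lambda^{-1/2}$. For the potentials, integrate (2.4) upward from $\beta=0$. ∎

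## 4. Stability of the self-similar solution

Lemma 3.3 applies where $\alpha n(\beta)$ is bounded. We now extend the comparison to a whole strip $0\le\beta\le\beta_*$.

### 4.1. The relative energy

Where $\tau,m>0$, we evaluate the reference functions at $(\tau,m)(\alpha,\beta)$ and set

$$W=v-f,\qquad\tilde b=b-\bar Ra,\qquad\tilde p=p-\bar Tq.$$

By (2.3), (2.5) and (3.6),

$$\tilde p_\alpha=-(K-\bar K)a^2q+E_1,\qquad W_\beta=q\tilde p+E_2,\tag{4.1}$$

where

$$\begin{aligned}D&=Kb^2p-\bar K\bar R^2\bar Ta^2q,\\ E_1&=(\cosh\bar\theta-\cosh\theta)a^2q\bar T_\tau+(\sinh\theta\,b^2-\sinh\bar\theta\,\bar R^2a^2)q\bar T_m+\bar TD,\\ E_2&=(\cosh\bar\theta-\cosh\theta)q^2f_m+(\sinh\theta\,p^2-\sinh\bar\theta\,\bar T^2q^2)f_\tau.\end{aligned}$$

The dual equations hold for $\tilde b_\beta$ and $W_\alpha$. For a union $\Gamma$ of horizontal and vertical segments, let

$$\mathcal F(\Gamma)=\int_\Gamma\Big(W^2a^2+\frac\tau m\tilde b^2\Big)|d\alpha|+\Big(\tilde p^2+\frac\tau mW^2q^2\Big)|d\beta|.$$

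This quantity is invariant under relabeling and scales like $\tau$.

### 4.2. One characteristic rectangle

The essential point of the next estimate is that $\mathcal F$ grows only logarithmically in the ratio $\Lambda$.

**Proposition 4.1.** *There is $C_*=C_*(c,u_\infty)$ such that for every $\Lambda\ge4$ there are $N_0$ and $C_\Lambda$ with the following property. Let $\mathcal R$ be a rectangle with lower left corner $(\alpha_0,\beta_0)$, at which $(\tau,m)=(\tau_0,m_0)\in(0,\infty)^2$. Suppose that $N=\sqrt{\tau_0m_0}\ge N_0$ and that*

- *$\tau/\tau_0$ and $m/m_0$ lie in $[\frac12,\Lambda]$ on the bottom and left sides,*
- *$\tau$ at least doubles along the bottom side, and $m$ along the left side,*
- *$m_0\mathcal F(\text{bottom}\cup\text{left})\le N\varepsilon^2$, where $0<\varepsilon\le N^{-0.49}$.*

*Then the following hold.*

*(i) $m_0\mathcal F(\Gamma)\le C_*(\ln\Lambda)^5N\varepsilon^2$ for every horizontal or vertical segment $\Gamma\subset\mathcal R$.*

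*(ii) $|W|\le C_\Lambda\varepsilon$ in $\mathcal R$. The variation of $\tau/\tau_0$ on vertical segments, and of $m/m_0$ on horizontal ones, is at most $C_\Lambda N^{-1.98}$.*

*(iii) $\int\sup_\alpha|q(\alpha,\beta)-q(\alpha_0,\beta)|^2d\beta\le C_\Lambda m_0N^{-0.9}$. There is a set $\mathcal B$ with $\int_{\mathcal B}q^2(\alpha_0,\beta)\,d\beta\le C_\Lambda m_0N^{-0.005}$ such that, on each horizontal segment with $\beta\notin\mathcal B$,*

$$q\ne0\qquad\text{and}\qquad|W|+\sqrt{m/\tau}\,|\tilde p/q|\le C_\Lambda N^{-0.008}\varepsilon.$$

*Proof.* Constants in $\lesssim$ may depend on $\Lambda$, while $C$ does not. By scaling we may assume $\tau_0=m_0=N$. Put

$$h=N^{-0.49},\qquad\delta=N^{-0.02}.$$

Relabel so that $(\alpha_0,\beta_0)=(N,N)$ and

$$a^2+\delta^2\tilde b^2=1\ \text{ on the bottom side},\qquad q^2+\delta^2\tilde p^2=1\ \text{ on the left side}.\tag{4.2}$$

By (2.5), $\mathcal R\subset[N,\Lambda N+1]^2$, and both sides have length $\gtrsim N$.

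We argue by continuity in $\alpha'$. Assume that in $\mathcal R'=\mathcal R\cap\{\alpha\le\alpha'\}$,

$$\tau,m\in[N/4,2\Lambda N],\qquad\mathcal F(\Gamma)\le2C_*(\ln\Lambda)^5\varepsilon^2\tag{4.3}$$

for all horizontal and vertical segments $\Gamma$. Steps 1–5 improve these bounds, so that they hold in all of $\mathcal R$. Under (4.3), $f,\bar R,\bar T$ and their derivatives in $(\tau,m)$ are $O(N^{-1/2})$. Each estimate in Steps 1–4 has a dual, with the same proof. We write $\|\cdot\|$ for the norm of $L^2(\mathcal R')$. The mixed $L^1L^2$ and $L^2L^1$ norms are then $\lesssim\sqrt N\,\|\cdot\|$.

*Step 1: the amplitude.* By (2.5) and (4.3), on all coordinate lines,

$$\int a^2d\alpha+\int q^2d\beta\lesssim N,\qquad\int b^2d\alpha+\int p^2d\beta\lesssim1.$$

Since $\theta$ is bounded and Lipschitz, (4.1) gives

$$|(W^2)_\beta|\lesssim W^2q^2+(1+|W|)\tilde p^2.$$

At some point of the left side, $W^2\lesssim\varepsilon^2/N$. Integrating from there, and using the dual inequality, we get $\sup W^2\lesssim\varepsilon^2(1+\sup|W|)$. Thus $|W|\lesssim\varepsilon$ and $|v|\lesssim h$.

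By (2.5), $\tau$ varies by $O(h^2)$ on vertical lines, and $m$ by $O(h^2)$ on horizontal lines. This is (ii). Together with (4.2) it gives

$$|\tau-\alpha|+|m-\beta|\lesssim h^2+Nh^4\lesssim N^{-0.96},\tag{4.4}$$

which improves the first part of (4.3). Since $\theta=O(v^2)$ and $K=O(|v|)$, we also obtain

$$\begin{aligned}|D|+h^{-1}|E_1|&\lesssim hb^2|\tilde p|+\big(h^3|W|a^2+h^3|a\tilde b|+h^2\tilde b^2\big)|q|,\\ |E_2|&\lesssim h^4\big(|W|q^2+|q\tilde p|\big)+h^3\tilde p^2.\end{aligned}\tag{4.5}$$

*Step 2: pointwise bounds.* By (2.3), (4.1) and (4.5),

$$\big|\partial_\alpha\ln(q^2+\delta^2\tilde p^2)\big|\lesssim\delta^{-1}hb^2+\delta\big(|W|a^2+h^4|a\tilde b|+h^3\tilde b^2\big).$$

The integral of the right side in $\alpha$ is $\lesssim h/\delta+\delta\sqrt N\varepsilon\lesssim N^{-0.01}$. Hence

$$|a|,|q|\le2,\qquad|\tilde b|,|\tilde p|\le2/\delta,\qquad|q(\alpha,\beta)-q(N,\beta)|\lesssim h/\delta.\tag{4.6}$$

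Let $Y=|Wa|+|Wq|+|\tilde b|+|\tilde p|$. Then $\|Y\|\lesssim\sqrt N\varepsilon$ and $|\tilde p_\alpha|\lesssim Y$. Integrating $(\tilde p^2)_\alpha$ and its dual gives

$$\int\sup_\alpha\tilde p^2\,d\beta+\int\sup_\beta\tilde b^2\,d\alpha\lesssim N\varepsilon^2.\tag{4.7}$$

*Step 3: $a^2$ and $q^2$ are close to one.* Lemma 3.2 and (2.5) give

$$(w^4)_\alpha=-4\bar K\bar R^2\bar Ta^2+O\big(h^6(1+b^2)\big).$$

Since $(q^2)_\alpha=-2Kb^2pq$, the main terms cancel in

$$\big|(q^2e^{-w^4/2})_\alpha\big|\lesssim|D|+h^6(1+b^2)\lesssim h^3Y+h^2\tilde b^2+h\tilde b^2|\tilde p|+h^6.$$

Integrate in $\alpha$ and take the $L^2_\beta$ norm. By (4.7) the result is $\lesssim Nh^4$. On the left side of $\mathcal R$ we have $|q^2-1|\le\delta|\tilde p|$. Therefore

$$\big\|\sup_\alpha|q^2-1|\big\|_{L^2_\beta}+\big\|\sup_\beta|a^2-1|\big\|_{L^2_\alpha}\lesssim\delta h=N^{-0.51}.\tag{4.8}$$

The sets where $q^2<\frac12$ on a vertical line, or $a^2<\frac12$ on a horizontal line, thus have measure $\lesssim1$. Since $|W|\lesssim\varepsilon$ and $|W_\beta|\lesssim|W|+|\tilde p|$, it follows that

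$$\|W\|_{H^1(\Gamma)}\lesssim\varepsilon\quad\text{on all horizontal and vertical segments }\Gamma.\tag{4.9}$$

*Step 4: the linearized equation.* From now on $Q$ means $Q(2\sqrt{\alpha\beta})$. Put $P=q\tilde p$ and $E_3=K-\bar K-QW$. Then

$$P_\alpha=-QW+E_4,\qquad W_\beta=P+E_2,\tag{4.10}$$

where

$$E_4=QW(1-a^2q^2)-E_3a^2q^2+qE_1+q_\alpha\tilde p.$$

By (4.8) and (4.9), $\|W(1-a^2q^2)\|\lesssim N^{-0.51}\varepsilon$. By (4.5) and (4.6),

$$|E_2|\lesssim\delta^{-1}h^3Y,\qquad|E_1|+|q_\alpha\tilde p|\lesssim\delta^{-1}\big(h^3Y+h\tilde b^2|\tilde p|\big).$$

By (4.6) and (4.7), $\|\tilde b^2\tilde p\|\lesssim\delta^{-1}\sqrt N\varepsilon^2$ and $\|\tilde b^2\tilde p\|_{L^1_\alpha L^2_\beta}\lesssim N\varepsilon^3$. Consequently

$$\begin{gathered}\|E_2\|\lesssim N^{-0.95}\varepsilon,\qquad\big\||E_1|+|q_\alpha\tilde p|\big\|\lesssim N^{-0.44}\varepsilon,\\ \big\||E_1|+|q_\alpha\tilde p|\big\|_{L^1_\alpha L^2_\beta}\lesssim N^{-0.45}\varepsilon.\end{gathered}\tag{4.11}$$

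Finally, (3.5), (4.4) and $K''(0)=0$ give

$$|E_3|\lesssim N^{-3/2}|W|+hW^2.\tag{4.12}$$

With $|W|\lesssim h$ this yields $\|E_3\|\lesssim N^{-0.48}\varepsilon$, which is not yet sufficient. It does show that

$$W_{\alpha\beta}+W=g+\partial_\alpha E_2,\qquad\|g\|+\|E_2\|\lesssim N^{-0.44}\varepsilon.$$

By (4.9) and Lemma A.3, $\|W^2\|\lesssim N^{0.45}\varepsilon^2$. Returning to (4.12), we obtain $\|E_3\|\lesssim N^{-0.53}\varepsilon$. Altogether,

$$\|E_4\|_{L^1_\alpha L^2_\beta}+\|E_2\|_{L^1_\beta L^2_\alpha}\lesssim N^{-0.01}\varepsilon.$$

By (4.2), the data of (4.10) have $L^2$ norm at most $2\varepsilon$ for large $N$. Lemma A.2 now gives

$$\iint_{\mathcal R'}\frac{W^2}\beta\,d\alpha\,d\beta\le C(\ln\Lambda)^5\varepsilon^2.\tag{4.13}$$

*Step 5: the energy inequality.* From (2.3) and (4.1),

$$(\tilde p^2)_\alpha+(QW^2a^2)_\beta=Q_\beta W^2a^2+E_5,$$

where

$$E_5=-2E_3a^2q\tilde p+2\tilde pE_1+2Qa^2WE_2-2QKW^2p^2ab.$$

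The last term is $\lesssim\delta^{-1}h^3(W^2+\tilde p^2)$ in absolute value. With Step 4 this gives $\iint|E_5|\lesssim N^{-0.03}\varepsilon^2$.

Add $\alpha/\beta$ times the dual identity, whose error we call $E_5'$. Since $|\alpha Q_\alpha|+|\beta Q_\beta|\le C$ and $(\alpha/\beta)_\beta<0$,

$$\Big(\tilde p^2+\frac\alpha\beta QW^2q^2\Big)_\alpha+\Big(QW^2a^2+\frac\alpha\beta\tilde b^2\Big)_\beta\le C\frac{W^2}\beta+|E_5|+\frac\alpha\beta|E_5'|.$$

Integrate over $[N,\alpha]\times[N,\beta]$ and use (4.4) and (4.13). For large $N$ we get $\mathcal F(\Gamma)\le C(\ln\Lambda)^5\varepsilon^2$, with $C$ independent of $\Lambda$ and $C_*$. The choice $C_*=\max(C,1)$ improves (4.3). Thus $\mathcal R'=\mathcal R$, and (i) and (ii) are proved.

*Step 6: most horizontal lines.* The first claim in (iii) follows from (4.6). By Chebyshev's inequality, outside a set $\mathcal B$ of measure $\lesssim N^{0.995}$,

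$$\int\tilde p^2d\alpha\le N^{0.005}\varepsilon^2,\qquad\int W^4d\alpha\le N^{-0.095}\varepsilon^4.$$

On such a line, $\min|W|$ and $\min|\tilde p|$ are $\lesssim N^{-0.4}\varepsilon$. Furthermore

$$\int W^2|W_\alpha|\,d\alpha\lesssim N^{-0.0475}\varepsilon^3,\qquad\int|\tilde p|^{3/2}|W|\,d\alpha\le N^{-0.02}\varepsilon^{5/2},$$

and $\int|E_1|\,d\alpha\lesssim h^2(\varepsilon+\sup_\alpha|\tilde p|)$. Integrating $(|W|^3)_\alpha$ and $(|\tilde p|^{5/2})_\alpha$ from the minimum points, we find $|W|+|\tilde p|\lesssim N^{-0.008}\varepsilon$. By (4.2) and (4.6), $q^2\ge\frac12$ on the line. This proves (iii). ∎

### 4.3. Iteration

Fix $\Lambda\ge4$ so large that $2C_*(\ln2\Lambda)^5\le\Lambda^{0.005}$. In the labels of Section 2, let $\beta_j$ be the least solution of $n(\beta_j)=\Lambda^j$. Consider the cells

$$\mathcal R_{ij}=[\Lambda^i,\Lambda^{i+1}]\times[\beta_j,\beta_{j+1}],\qquad j<j_0,\quad i+j\ge l_0.$$

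We call $l=i+j$ the level of the cell.

**Proposition 4.2.** *If first $l_0$ and then $-j_0$ are chosen large enough, then Proposition 4.1 applies to every cell, with ratio $2\Lambda$ and some $\varepsilon\le N^{-0.495}$. In all cells, with $\rho=2\sqrt{\tau m}$,*

$$\tau\asymp\alpha,\qquad m\asymp n(\beta),\qquad|v|\le C\rho^{-0.49},\qquad\mathcal F(\Gamma)\le C\rho^{0.01},$$

*where $\Gamma$ is any horizontal or vertical segment in the cell.*

*Proof.* Let $d_l$ be the supremum of $|\ln(\tau/(G_\infty\alpha))|$ and $|\ln(m/(G_\infty n))|$ over the cells of level $l$.

For a cell of level $l_0$ we use Lemma 3.3 with $\lambda=\Lambda^{-j}$. By (3.7), the cell is mapped into $[\Lambda^{l_0},\Lambda^{l_0+1}]\times[1,\Lambda+1]$. By (3.3) and Lemma 3.1, $d_{l_0}\le0.1$ if $l_0$ and then $-j_0$ are large. The rescaled $\mathcal F$ of each side is $O(\lambda^{-1})$. In the original variables, $\mathcal F(\text{bottom}\cup\text{left})$ is therefore at most a constant $C_0$ that does not depend on $j$ or $j_0$.

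We claim that on every level

$$d_l\le0.2,\qquad\mathcal F(\text{bottom}\cup\text{left})\le C_0\Lambda^{0.005\,l}.$$

Suppose that these bounds hold on the bottom and left sides of a cell. They imply the first two hypotheses of Proposition 4.1, with $N^2\asymp\Lambda^l$. Define $\varepsilon$ by $N\varepsilon^2=m_0C_0\Lambda^{0.005\,l}$. Since $m_0\le C\Lambda^{j_0}$, we have $\varepsilon\le N^{-0.495}$ once $-j_0$ is large. So the proposition applies.

The bottom and left sides of a cell of level $l+1$ are sides of two cells of level $l$. Part (i) and the choice of $\Lambda$ therefore propagate the bound on $\mathcal F$. Part (ii) gives $d_{l+1}\le d_l+C\Lambda^{-0.99\,l}$, and these increments add up to less than $0.1$ for large $l_0$. This proves the claim, and the stated estimates follow from (i) and (ii). ∎

## 5. Prediction of the large-time behavior

Let $\beta_*=\beta_{j_0}$ and $\Sigma=\{\alpha\ge0,\ 0\le\beta\le\beta_*\}$. The cells cover the part of $\Sigma$ where $\alpha n(\beta)\ge Z_0:=\Lambda^{l_0+2}$. We first locate this part in Eulerian coordinates.

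**Lemma 5.1.** *If $\beta\le\beta_*$ and $n(\beta)>0$, then $m(\alpha,\beta)$ has a limit $m_\infty(\beta)\asymp n(\beta)$ as $\alpha\to\infty$. Uniformly in $\Sigma$, as $\alpha n(\beta)\to\infty$,*

$$\begin{gathered}v\to0,\qquad x/t\to1,\qquad\rho=2\sqrt{\tau m_\infty}+o(1),\\ x-t=(\gamma+o(1))\sqrt{t/m_\infty},\qquad M=(1+o(1))m_\infty.\end{gathered}$$

*Proof.* Summing Proposition 4.1(ii) along a horizontal line gives $m=m_\infty(1+O(\rho^{-1.98}))$. Thus $\varrho=2\sqrt{\tau m_\infty}$ equals $\rho+O(\rho^{-0.98})$, and

$$v=f(\varrho)+W+O(\varrho^{-1.48}).$$

On this line,

$$d(x-t)=2\tanh\theta\,d\tau=(2v^2+O(v^4))\,d\tau,\qquad d\tau=\frac{\varrho\,d\varrho}{2m_\infty}.$$

At $\alpha=Z_0/n(\beta)$ we have $|x-t|\le C(1+\tau)\le C/m_\infty$. From that point on, Proposition 4.2 gives

$$\int W^2d\tau\le C\varrho^{0.01},\qquad\int v^4d\tau\le C\varrho^{0.04}/m_\infty.$$

Both are $o(\varrho/m_\infty)$, because $m_\infty$ is bounded. By Lemma 3.2,

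$$\int2f(\varrho)^2\,d\tau=(\gamma+o(1))\frac\varrho{2m_\infty}.$$

The Cauchy–Schwarz inequality for the cross terms now gives $x-t=(\gamma+o(1))\sqrt{\tau/m_\infty}$. In particular $(x-t)/\tau=O(1/\rho)$, so $\tau/t\to1$ and $x/t\to1$.

On vertical lines, $dM=(1+\tanh\theta)\,dm$, and $M=m=0$ at $\beta=0$. For fixed large $Z$, the part where $\alpha n\le Z$ contributes $O(Z/\alpha)=o(m)$. On the remaining part $\theta\le CZ^{-0.49}$. Hence $M/m\to1$. ∎

### 5.1. The asymptotic profile

**Theorem 5.2 (Universal profile).** *Assume (A1)–(A3), and let $u$ be the conservative solution. There is $y_0>0$ such that*

$$\lim_{t\to\infty}\ \sup_{|x|\ge t+y_0\sqrt t}\big|u(t,x)-\Phi(|x|/t)\big|=0,\tag{5.1}$$

*and, for each sign and every $y\ge y_0$,*

$$\lim_{t\to\infty}\mathcal E\big(t,\{\pm x>t+y\sqrt t\}\big)=\frac{\gamma^2}{2y^2}.\tag{5.2}$$

*Moreover, for large $t$ and all $s>0$,*

$$\mathcal E(t,\{|x|>t+s\})\le Ct/s^2.\tag{5.3}$$

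*The profile $\Phi$ and the constant $\gamma$ depend only on $c$ and $u_\infty$.*

*Proof.* We treat $x>0$, at first under the assumption $n\not\equiv0$.

Points with $\alpha\le0$ and $t>0$ have $\beta>0$, and hence $x\le0$. Points with $\alpha\ge0\ge\beta$ have $x\ge c_\infty t$, $u=u_\infty$ and $M=0$. If $\alpha\ge0$ and $\beta\ge\beta_*$, then monotonicity in $\beta$ and Lemma 5.1 give

$$x-t\le(x-t)(\alpha,\beta_*)\le C\big(1+\sqrt{t(\alpha,\beta_*)}\big)\le C(1+\sqrt t).$$

For large $y_0$ it is therefore enough to consider points of $\Sigma$.

Take a sequence of points in $\Sigma$ with $t\to\infty$. Then $\alpha\to\infty$. After passing to a subsequence, $\alpha n(\beta)\to z\in[0,\infty]$.

*Case 1: $z<\infty$.* Apply Lemma 3.3 with $\lambda=\alpha$. The new labels tend to $(1,z)$. By (3.3), $v\to F(z)$, $x/t\to e^{2H}>1$, and $tM$ is bounded. Hence $u-\Phi(x/t)\to0$, and $M(x-t)^2/t$ is bounded.

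*Case 2: $z=\infty$.* By Lemma 5.1, both $u$ and $\Phi(x/t)$ tend to $0$, and $M(x-t)^2/t\to\gamma^2$.

This proves (5.1). With (2.7) it also proves (5.3) for $s\ge y_0\sqrt t$, and for smaller $s$ that bound follows from conservation of energy. A sequence with $x=t+y\sqrt t$ must fall under Case 2, which gives (5.2). The region $x<0$ is handled by reflection in $x$.

It remains to exclude $n\equiv0$. In that case $v=v_\infty$ and $M=0$ on $\{\alpha=0,\ \beta\ge0\}$. So for $t>0$ there is no energy to the right of $x=-c_\infty t$.

If the reflected solution has $n\not\equiv0$, then (5.2) places a positive amount of energy at $x=-t+O(\sqrt t)$. This is impossible, since $c_\infty>1$. If the reflected solution also has $n\equiv0$, then there is no energy to the left of a line $x=x_1+c_\infty t$. Once the two lines have crossed, the total energy vanishes, contrary to (A3). ∎

### 5.2. The total energy

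Scale invariance provides a conservation law, which turns (5.3) into a bound on the whole line.

**Theorem 5.3 (Location of the energy).** *Assume (A1)–(A3). There is $C>0$ such that, for large $t$,*

$$C^{-1}\sqrt t\le\int_{\mathbb R}\big||x|-t\big|\,d\mathcal E(t)\le C\sqrt t,\qquad\int_{\mathbb R}(c(u)-1)\,d\mathcal E(t)\le\frac C{\sqrt t}.$$

*In particular, $\mathcal E(t,\{|x|\le(1-s)t\})\le C/(s\sqrt t)$ for $0<s<1$.*

*Proof.* The lower bound follows from (5.2).

By (2.4), $dx\wedge dL=dt\wedge dM$, so the form $x\,dL-t\,dM$ is closed. It vanishes in the two constant regions on either side of the data. Its integral over $\mathcal C_t$ is therefore independent of $t$.

Since $c\ge1$, the measures

$$\pi_\pm=\tfrac12(\mu+\nu)\pm\tfrac1{2c(u)}(\nu-\mu)$$

satisfy $\pi_\pm\ge\frac12(1-1/c(u))\,\mathcal E\ge0$ and $\pi_++\pi_-=\mathcal E$. In terms of these, the conservation law reads

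$$\int(t-x)\,d\pi_++\int(t+x)\,d\pi_-=\text{const}.$$

By (5.3), the negative parts of the two integrals are bounded by

$$\int(|x|-t)_+\,d\mathcal E\le C\int_0^\infty\min(1,t/s^2)\,ds\le C\sqrt t.$$

Hence $\int|t-x|\,d\pi_++\int|t+x|\,d\pi_-\le C\sqrt t$. The two upper bounds follow from $|t\pm x|\ge\big||x|-t\big|$ and $|t-x|+|t+x|\ge2t$. ∎

### 5.3. Wave breaking along forward characteristics

**Theorem 5.4 (Late breaking times).** *Assume (A1)–(A3), and let $y_0$ be sufficiently large. For almost every $y>y_0$ there is a forward characteristic $x=t+(y+o(1))\sqrt t$ along which, as $t\to\infty$,*

$$u=\sqrt{\frac y2}\;t^{-1/4}\big(\cos\Theta(t)+o(1)\big),\qquad\frac1S=-\frac y\gamma\sqrt{\frac y2}\;t^{1/4}\big(\sin\Theta(t)+o(1)\big),$$

*where*

$$\Theta(t)=\phi\Big(\frac{2\gamma}y\sqrt t+\frac\gamma2\Big).$$

*For every large integer $k$, this characteristic breaks exactly once while $|\Theta(t)-k\pi|\le\pi/2$. The breaking time $t_k$ satisfies $\Theta(t_k)=k\pi+o(1)$. In particular $t_k\sim\big(\pi yk/(2\gamma)\big)^2$.*

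By reflection, the same statement holds for $R$ along backward characteristics.

*Proof.* Fix $j<j_0$, and let $q_i=q(\Lambda^i,\cdot)$ on $[\beta_j,\beta_{j+1}]$. By Proposition 4.1(iii), $q_i$ converges in $L^2$, at a geometric rate, to some $q_\infty$. By (2.5), $m_\infty$ is absolutely continuous on this interval, with $m_\infty'=q_\infty^2$.

The exceptional sets $\mathcal B_i$ of the cells $\mathcal R_{ij}$ satisfy

$$\sum_i\int_{\mathcal B_i}q_\infty^2\,d\beta\le2\sum_i\Big(\int_{\mathcal B_i}q_i^2\,d\beta+\|q_i-q_\infty\|_{L^2}^2\Big)<\infty.$$

By the Borel–Cantelli lemma, $m_\infty$ maps $\limsup\mathcal B_i$ to a null set. Now let $j$ vary. For almost every $y>\gamma/\sqrt{m_\infty(\beta_*)}$, we find a horizontal line with $m_\infty=\gamma^2/y^2$ that is exceptional in only finitely many cells.

On this line, Lemma 5.1 gives $x=t+(y+o(1))\sqrt t$. Therefore

$$\sqrt\tau=\sqrt t+\frac y4+o(1),\qquad\rho=\frac{2\gamma}y\sqrt t+\frac\gamma2+o(1).$$

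Since $\varepsilon\le N^{-0.495}$, Proposition 4.1(iii) shows that eventually $q\neq0$ and

$$v=f(\rho)+O(\rho^{-0.503}),\qquad\frac pq=\sqrt{\frac\tau m}\,\big(w(\rho)+O(\rho^{-0.503})\big).$$

Lemma 3.2 now yields the formulas for $u=v+O(v^3)$ and $1/S=p/q$.

Consequently $p$ can vanish only where $\sin\Theta=o(1)$, and it changes sign on each late interval $|\Theta-k\pi|\le\pi/4$. On such an interval $K(v)q$ does not vanish. By (2.3) and (2.4), $dp=-e^\theta Kq\,dt$ along the characteristic. So $p$ is strictly monotone in $t$ there, and it has exactly one zero. ∎

### 5.4. Remark

The number $y_0$ depends on the data. Theorems 5.2 and 5.4 describe a positive amount of energy in each direction, but we have not shown that they describe all of it. For the rest we have only the bounds of Theorem 5.3. We expect (5.2) to hold whenever $\gamma^2/(2y^2)<\pi_\pm(\mathbb R)$. A proof would have to dispense with the smallness of $\varepsilon$ in Proposition 4.1. The pointwise behavior of $u$ in $|x|<t$, and the case $c'(u_\infty)=0$, are also left open.

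## Appendix A. Linear estimates

Throughout, $Q$ is given by (3.5). Thus

$$Q-1=\frac{2\sigma}\rho\big(2+e^{2i\phi}+e^{-2i\phi}\big),\qquad\phi'=1+\frac\sigma\rho.$$

**Lemma A.1.** *Let $k\in\mathbb R$, and let*

$$\psi'=\frac{ik}\rho\psi+\chi,\qquad\chi'=-\frac{ik}\rho\chi-Q\psi.$$

*Then, for $1\le\rho_1\le\rho$ and with $C$ independent of $k$,*

$$|(\psi,\chi)(\rho)|\le C\big(1+\ln(\rho/\rho_1)\big)\,|(\psi,\chi)(\rho_1)|.$$

*Proof.* Let $\ell$ be a large constant. It suffices to treat the ranges $\rho\le k^2/\ell$ and $\rho\ge k^2/\ell$ separately, with no logarithm in the first.

*The range $1\le\rho\le k^2/\ell$.* Put $\omega=\sqrt{1+k^2/\rho^2}$, $\mathcal N=|\psi|^2+|\chi|^2$, and

$$\Xi=2\operatorname{Re}(\psi\bar\chi)-\frac i\omega\Big(|\chi|^2-|\psi|^2-\frac{2k}\rho\operatorname{Im}(\psi\bar\chi)\Big).$$

Then $|\Xi|\le\mathcal N$. Differentiation gives, uniformly in $k$,

$$\mathcal N'=(1-Q)\operatorname{Re}\Xi,\qquad\Xi'=2i\omega\Xi+O(\mathcal N/\rho).$$

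Let $d=\rho(\omega-1)$. Since $|\omega'|\le2(\omega-1)/\rho$, we have for $j=-1,0,1$ that

$$\frac{e^{2ij\phi}\Xi}\rho=\Big(\frac{e^{2ij\phi}\Xi}{2i\rho(\omega+j)}\Big)'+O\Big(\frac{\mathcal N}{\rho d}\Big).$$

Hence there is a function $\mathcal N(1+O(1/d))$ whose derivative is $O(\mathcal N/(\rho d))$. Now $1/d\le2\rho/k^2+1/|k|$. So in this range $1/d$ is small, and $\int d\rho/(\rho d)\le C$. Gronwall's inequality gives $\mathcal N(\rho)\le C\mathcal N(\rho_1)$.

*The case $k=0$.* We may take $\psi$ real. The function $V=(\psi-i\psi')e^{-i\phi}$ satisfies

$$V'=\frac{2i\sigma}\rho\operatorname{Re}V+\frac1\rho\mathcal A(\phi)V,$$

where $\mathcal A$ is a periodic family of real-linear maps with mean zero. Let $\mathcal A_1$ be a periodic primitive of $\mathcal A$. For large $\rho$, the function $\tilde V=V-\rho^{-1}\mathcal A_1(\phi)V$ solves

$$\tilde V'=\frac{2i\sigma}\rho\operatorname{Re}\tilde V+O(\rho^{-2}|\tilde V|).$$

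Without the error term, $\operatorname{Re}\tilde V$ is constant and $\operatorname{Im}\tilde V$ grows logarithmically. Since

$$\int_{\rho_1}^\infty\rho^{-2}\big(1+\ln(\rho/\rho_1)\big)\,d\rho=\frac2{\rho_1},\tag{A.1}$$

Duhamel's formula and Gronwall's inequality for $|\tilde V|/(1+\ln(\rho/\rho_1))$ give the claim.

*The range $\rho\ge\rho_1\ge\max(1,k^2/\ell)$.* Here $|(\psi,\chi)|\asymp|(\psi,\psi')|$, and

$$\psi''+Q\psi=-(k^2+ik)\rho^{-2}\psi.$$

As $(k^2+|k|)/\rho_1\le2\ell$, the claim follows from the case $k=0$ by the same use of (A.1). ∎

**Lemma A.2.** *Let $N\ge1$, $\Lambda\ge4$, and let $\mathcal R\subset[N,2\Lambda N]^2$ be a rectangle with corner $(N,N)$. Suppose that bounded functions satisfy*

$$P_\alpha=-Q(2\sqrt{\alpha\beta})W+g_1,\qquad W_\beta=P+g_2\qquad\text{in }\mathcal R.$$

*Set*

$$\epsilon=\|W(\cdot,N)\|_{L^2}+\|P(N,\cdot)\|_{L^2}+\|g_1\|_{L^1_\alpha L^2_\beta}+\|g_2\|_{L^1_\beta L^2_\alpha}.$$

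*Then $\iint_{\mathcal R}W^2\beta^{-1}\,d\alpha\,d\beta\le C(\ln\Lambda)^5\epsilon^2$, with $C$ independent of $N$ and $\Lambda$.*

*Proof.* Let $(W^0,P^0)$ solve the same problem with $Q$ replaced by $1$. The identity

$$\big((P^0)^2\big)_\alpha+\big((W^0)^2\big)_\beta=2P^0g_1+2W^0g_2$$

gives $\sup_\beta\|W^0\|_{L^2_\alpha}\le C\epsilon$. Hence $\iint(W^0)^2/\beta\le C\epsilon^2\ln\Lambda$.

The difference $W^1=W-W^0$ has zero data and solves

$$W^1_{\alpha\beta}+QW^1=g:=(1-Q)W^0\mathbf 1_{\mathcal R}.$$

Extend it to $[N,\infty)^2$ by solving this equation, and by zero to the rest of the positive quadrant. Put

$$\alpha=\tfrac\rho2e^s,\qquad\beta=\tfrac\rho2e^{-s},\qquad\psi=\sqrt\alpha\,W^1,\qquad\chi=\sqrt\beta\,W^1_\beta.$$

Then

$$\psi_\rho=\rho^{-1}\psi_s+\chi,\qquad\chi_\rho=-\rho^{-1}\chi_s-Q\psi+\sqrt\alpha\,g.$$

These functions have compact support in $s$ and vanish for $\rho<2N$. Take the Fourier transform in $s$, and use Lemma A.1 together with $|Q-1|\le C/\rho$. For $\rho\le4\Lambda N$ this gives

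$$\|\psi(\rho)\|_{L^2_s}\le C\ln\Lambda\int_{2N}^{4\Lambda N}\big\|\sqrt\alpha\,W^0\mathbf 1_{\mathcal R}\big\|_{L^2_s}\frac{d\rho'}{\rho'}.$$

Since $d\alpha\,d\beta/(\alpha\beta)=2\,ds\,d\rho/\rho$, the Cauchy–Schwarz inequality yields

$$\iint_{\mathcal R}\frac{(W^1)^2}\beta\le C(\ln\Lambda)^4\iint_{\mathcal R}\frac{(W^0)^2}\beta.\qquad∎$$

The last lemma uses Strichartz's inequality [16]. It states that solutions of $\psi_{TT}-\psi_{XX}+\psi=0$ on $\mathbb R^2$ satisfy

$$\|\psi\|_{L^6(\mathbb R^2)}\le C\big(\|\psi(0)\|_{H^{1/2}}+\|\psi_T(0)\|_{H^{-1/2}}\big).$$

With $T=\alpha+\beta$ and $X=\alpha-\beta$, Duhamel's formula gives

$$\|\psi\|_{L^6}\le C\|\psi_{\alpha\beta}+\psi\|_{L^1_TL^2_X}\qquad\text{for }\psi\in C_c^\infty(\mathbb R^2).\tag{A.2}$$

**Lemma A.3.** *Let $N\ge1$, and let $\mathcal R$ be a rectangle with sides at most $2\Lambda N$. Suppose that $|W|\le1$, that $\|W\|_{H^1(\Gamma)}\le1$ on all horizontal and vertical segments, and that*

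$$W_{\alpha\beta}+W=g_1+\partial_\alpha g_2,\qquad\|g_1\|_{L^2}+\|g_2\|_{L^2}\le N^{-0.44}.$$

*Then $\iint_{\mathcal R}W^4\le C_\Lambda N^{0.9}$.*

*Proof.* The points within distance $N^{0.9}$ of $\partial\mathcal R$ contribute $O(N^{0.9})$. If there are no other points, we are done.

Otherwise, let $\eta=\eta_1(\alpha)\eta_2(\beta)$ be a smooth cutoff supported in $\mathcal R$, equal to one off this layer, with $|\eta_i'|\lesssim N^{-0.9}$. The terms $\eta_\alpha W_\beta$, $\eta_\beta W_\alpha$, $\eta_{\alpha\beta}W$ and $\eta_\alpha g_2$ have $L^2$ norm $\lesssim N^{-0.45}$. So $\eta W$ satisfies an equation of the same form on $\mathbb R^2$.

Let $\psi$ be the mollification of $\eta W$ at scale $N^{-0.05}$. Since $\|\nabla(\eta W)\|_{L^2}^2\lesssim N$,

$$\|\eta W-\psi\|_{L^4}^4\lesssim\|\eta W-\psi\|_{L^2}^2\lesssim N^{0.9}.$$

Moreover $\|\psi_{\alpha\beta}+\psi\|_{L^2}\lesssim N^{-0.39}$, so (A.2) gives $\|\psi\|_{L^6}\lesssim N^{0.11}$. Hence

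$$\|\psi\|_{L^4}^4\le\|\psi\|_{L^2}\|\psi\|_{L^6}^3\lesssim N^{0.83}.\qquad∎$$

## References

1. V. Banica and L. Vega, *Scattering for 1D cubic NLS and singular vortex dynamics*, J. Eur. Math. Soc. 14 (2012).
2. A. Bressan, G. Chen and Q. Zhang, *Unique conservative solutions to a variational wave equation*, Arch. Ration. Mech. Anal. 217 (2015).
3. A. Bressan and Y. Zheng, *Conservative solutions to a nonlinear variational wave equation*, Comm. Math. Phys. 266 (2006).
4. C. M. Dafermos, *The second law of thermodynamics and stability*, Arch. Ration. Mech. Anal. 70 (1979).
5. J.-M. Delort, *Existence globale et comportement asymptotique pour l'équation de Klein–Gordon quasi linéaire à données petites en dimension 1*, Ann. Sci. École Norm. Sup. 34 (2001).
6. S. T. Galtung and K. Grunert, *Wave breaking for the nonlinear variational wave equation*, arXiv:2502.19889.
7. Y. Gao, H. Liu and T. K. Wong, *Asymptotic behavior of conservative solutions to the Hunter–Saxton equation*, arXiv:2208.09868.
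8. R. T. Glassey, J. K. Hunter and Y. Zheng, *Singularities of a variational wave equation*, J. Differential Equations 129 (1996).
9. H. Holden and X. Raynaud, *Global semigroup of conservative solutions of the nonlinear variational wave equation*, Arch. Ration. Mech. Anal. 201 (2011).
10. J. K. Hunter and R. Saxton, *Dynamics of director fields*, SIAM J. Appl. Math. 51 (1991).
11. J. K. Hunter and Y. Zheng, *On a nonlinear hyperbolic variational equation. I. Global existence of weak solutions*, Arch. Ration. Mech. Anal. 129 (1995).
12. S. Klainerman, *Global existence of small amplitude solutions to nonlinear Klein–Gordon equations in four space-time dimensions*, Comm. Pure Appl. Math. 38 (1985).
13. S. Li and P. D. Miller, *On the Maxwell–Bloch system in the sharp-line limit without solitons*, arXiv:2105.13293.
14. S. V. Manakov, *Propagation of an ultrashort optical pulse in a two-level laser amplifier*, Sov. Phys. JETP 56 (1982).
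15. R. A. Saxton, *Dynamic instability of the liquid crystal director*, Contemp. Math. 100 (1989).
16. R. S. Strichartz, *Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations*, Duke Math. J. 44 (1977).
17. P. Zhang and Y. Zheng, *Rarefactive solutions to a nonlinear variational wave equation of liquid crystals*, Comm. Partial Differential Equations 26 (2001).
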